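# Optimal Bounds for Refuting Subset Sum by Sums of Squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sum-of-squares refutation of a subset sum equation in $n$ Boolean variables has degree $\Omega(n)$. The weights are arbitrary, and the target need only stay away from the two ends of its range. The bound matches the trivial upper bound and covers random instances of every density. To our knowledge, a linear bound was previously available only for equal weights (Grigoriev, 2001), and the best bound for random weights was $n^{\delta}$ for a small constant $\delta$. The proof follows Sherstov in pairing a Fourier estimate with an exact correction. We also settle the bit complexity problem for CNF formulas: some formulas have sum-of-squares refutations of constant degree, yet all their refutations require exponentially many bits.

## 1. Introduction

A *sum-of-squares refutation* of equations $f_1=\cdots=f_r=0$ in Boolean variables is an identity
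$$-1=\sum_k p_k^2+\sum_i q_if_i \tag{1}$$
valid on the whole cube, where $p_k,q_i$ are real polynomials. Low-degree refutations capture the standard semidefinite relaxations of combinatorial problems. Degree lower bounds are therefore a principal form of evidence that a problem is hard on average.

One of the oldest such problems is *subset sum*, which asks for a solution to
$$a_1y_1+\cdots+a_ny_n=b,\qquad y\in\{0,1\}^n. \tag{2}$$
Its random instances are hard for branch-and-bound [6] and underlie cryptographic constructions [13]. When the weights have $n^2$ bits, on the other hand, lattice reduction finds a planted solution in polynomial time [16, 8].

An unsatisfiable equation (2) always has a refutation of degree $n+1$. Table 1 lists the lower bounds known to us. Impagliazzo, Pudlák, and Sgall [14] obtained a linear bound for all weights, but in polynomial calculus, which cannot reason about inequalities. For sums of squares, Grigoriev [11] obtained a linear bound when all weights are equal. His theorem has been reproved several times [17, 19, 15], always using the symmetry of the instance. For Gaussian weights and a central target, a bound of $n^\delta$ follows from the work of Ghosh et al. [10] on Boolean vectors in random subspaces.

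| Weights | Proof system | Degree | Reference |
|---|---|---|---|
| arbitrary | polynomial calculus | $\Theta(n)$ | [14] |
| equal | sum of squares | $\Theta(n)$ | [11] |
| Gaussian | sum of squares | $\geq n^{\delta}$ | [10] |
| arbitrary | sum of squares | $\Theta(n)$ | this paper |

*Table 1. Degree needed to refute subset sum, for targets in the bulk of the range.*

### Our Results

We show that neither symmetry nor randomness is needed.

**Theorem 1 (Main result).** *Let $B,\gamma>0$, let $a_1,\dots,a_n\in[0,B]$ be reals with sum $A$, and let $\gamma nB\le b\le A-\gamma nB$. Then every sum-of-squares refutation of (2) has degree greater than $\gamma^2n/1000$.*

In Section 6 we deduce that random instances require degree $\Omega(n)$ and size $2^{\Omega(n)}$, regardless of how many bits the weights have. This includes the instances that lattice reduction solves efficiently.

Our second result concerns the coefficients in (1). O'Donnell [18] observed that low-degree proofs may need doubly exponential coefficients, in which case the ellipsoid method is not guaranteed to find them efficiently. Raghavendra and Weitz [20] showed that this can happen with Boolean variables. Hakoniemi [12] strengthened their example to one in which every refutation has exponential bit size. These examples use global polynomial equations, and [12] leaves open the case of CNF formulas. We resolve that case.

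**Theorem 2.**

1. *There is a family of 6-CNF formulas that have sum-of-squares refutations of degree 8, but all of whose sum-of-squares refutations have bit size $\exp(L^{\Omega(1)})$, where $L$ is the number of variables.*
2. *PosSLP reduces in polynomial time to deciding whether a 3-CNF formula has a sum-of-squares refutation of degree at most 6.*

Here PosSLP [1] is the problem of deciding whether a straight-line program over $+,-,\times$ with input $1$ computes a positive integer. Its reduction to general semidefinite feasibility is due to Tarasov and Vyalyi [22].

### Our Techniques

Our starting point is Sherstov's lower bound on the threshold degree of the intersection of two halfspaces [21]. That proof also needed a substitute for symmetrization when the weights are unequal. It has three steps:

1. Fourier analysis shows that, up to exponentially small errors, low-degree polynomials learn nothing about a level set of the weighted sum except its level.
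2. A small change of distribution removes the errors exactly.
3. The Boolean problem then reduces to a problem about a real variable.

Sections 3 and 4 give analogues of the first two steps for sums of squares.

The new difficulty is that our level set is empty and so supports no distribution. We replace its indicator by the signed density $\sin(\ell-t)/(\ell-t)$, where $\ell=t$ is the equation, and we must prove that squares have nonnegative integral. Modulo the equation, every polynomial is *harmonic*, meaning constant in the direction of the weight vector. We show that the square of a harmonic polynomial is almost independent of $\ell$, even when its degree is linear in $n$. Harmonic polynomials are a familiar tool for equal weights [7, 15], but our estimate uses no representation theory. For the correction step, an uncertainty inequality takes over the role that diagonal dominance plays in [21].

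Theorem 2 applies the resulting real variables to the repeated-squaring system of [18, 20]. It needs only equal weights, for which Grigoriev's theorem would also suffice. Its new ingredient is a CNF encoding of global equations that gives a low-degree proof no extra power.

## 2. Preliminaries

**Notation.** We work on the cube $\{-1,1\}^n$ with the uniform distribution. We write $\langle f,g\rangle=\mathbf E[fg]$ and $\|f\|$ for the $L^2$ norm. Functions are identified with their multilinear expansions $\sum_S\hat f(S)\chi_S$, where $\chi_S=\prod_{j\in S}x_j$. The real polynomials of degree at most $k$ form the space $P_k$. Bonami's inequality [5] states that
$$\|p^2\|\le 3^k\|p\|^2,\qquad p\in P_k. \tag{3}$$
For $|s|\le1$ we use the elementary bounds
$$e^{-s^2}\le\cos s\le e^{-s^2/2},\quad \sin^2s\ge0.7s^2,\quad |\tan s-s|\le|s|^3,\quad \tan^2s\le3s^2. \tag{4}$$

**Derivatives.** For $v\in\mathbb R^n$, the derivative in direction $v$ and its adjoint are
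$$\partial_v\chi_S=\sum_{j\in S}v_j\chi_{S\setminus\{j\}},\qquad \partial_v^*\chi_S=\sum_{j\notin S}v_j\chi_{S\cup\{j\}}.$$
Multiplication by $v\cdot x$ is the operator $\partial_v+\partial_v^*$. By Cauchy–Schwarz, $\|\partial_vp\|^2\le\|v\|_2^2\sum_S|S|\,\hat p(S)^2$. This bound and adjointness give
$$\|\partial_vp\|\le\sqrt k\,\|v\|_2\|p\|,\qquad \|\partial_v^*p\|\le\sqrt{k+1}\,\|v\|_2\|p\|,\qquad p\in P_k. \tag{5}$$
The operators belonging to distinct coordinates commute, so
$$(\partial_v\partial_v^*-\partial_v^*\partial_v)\chi_S=\Big(\|v\|_2^2-2\sum_{j\in S}v_j^2\Big)\chi_S. \tag{6}$$

**Refutations.** A *literal* is a function $(1\pm x_j)/2$, and a *monomial* is a product of literals. A clause is represented by the monomial that indicates its falsifying assignment. The polynomials $p_k,q_i$ in (1) are written as linear combinations of monomials. We measure a refutation in four ways.

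- Its *degree* is the maximum of the numbers $2\deg p_k$ and $\deg q_i+\deg f_i$.
- Its *size* is the total number of monomials.
- Its *norm* is $\sum_k|p_k|^2+\sum_i|q_i|$, where $|p|$ is the sum of the absolute values of the coefficients.
- Its *bit size*, when the coefficients are rational, is their total binary length. Here we also allow a positive rational factor in front of each square.

A refutation of bit size $s$ has size at most $s$ and norm $2^{O(s)}$.

**Theorem 2.1 (Atserias and Hakoniemi [2]).** *If equations of degree at most $k$ in $n$ Boolean variables have a refutation of size $s$, then they have one of degree $O(\sqrt{n\log s}+k)$.*

**Pseudo-expectations.** A *pseudo-expectation of degree $2d$* for a linear equation $\ell=t$ is a linear functional $\tilde{\mathbf E}$ on $P_{2d}$ such that
$$\tilde{\mathbf E}[1]=1,\qquad \tilde{\mathbf E}[p^2]\ge0\quad(p\in P_d),\qquad \tilde{\mathbf E}[(\ell-t)q]=0\quad(q\in P_{2d-1}).$$
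Applying $\tilde{\mathbf E}$ to (1) rules out refutations of degree at most $2d$. Also $|\tilde{\mathbf E}[\chi_S]|\le1$ for $|S|\le 2d$. To see this, split $S$ into sets $S',S''$ of size at most $d$ and consider $(\chi_{S'}\pm\chi_{S''})^2$.

## 3. Analysis of Weighted Sums

Throughout Sections 3 and 4, we fix $w\in[-1,1]^n$ and put
$$\ell=w\cdot x,\qquad W=\|w\|_2^2.$$
We also fix a real $t$ and an integer $d$ with
$$|t|\le\sqrt W/2,\qquad 1\le d\le W/1000.$$
Our substitute for the level set $\{\ell=t\}$ is the real-valued density
$$K=\int_{-1}^1e^{i\theta(\ell-t)}\,d\theta=\frac{2\sin(\ell-t)}{\ell-t}.$$
We will show that $K$ nearly annihilates the multiples of $\ell-t$ and is positive on the squares of a complementary set of polynomials. Call a polynomial $h$ *harmonic* if $\partial_wh=0$.

**Lemma 3.1.** *Every $p\in P_k$ can be written as $p=h+(\ell-t)q$, with $h\in P_k$ harmonic and $q\in P_{k-1}$.*

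*Proof.* We use induction on $k$. Constants are harmonic. Within the homogeneous polynomials of degree $k\ge1$, the kernel of $\partial_w$ is the orthogonal complement of the image of $\partial_w^*$. The degree-$k$ part of $p$ is therefore $h_0+\partial_w^*q_0$, with $h_0$ harmonic and $q_0\in P_{k-1}$. The induction hypothesis now applies to $p-h_0-(\ell-t)q_0\in P_{k-1}$. ∎

The next two lemmas treat high and low frequencies, respectively.

**Lemma 3.2.** *For $f\in P_k$ and $\phi\in\mathbb R^n$,*
$$\big|\mathbf E[fe^{i\phi\cdot x}]\big|\le\|f\|\exp\Big(\frac k2-0.3\sum_j\sin^2\phi_j\Big).$$

*Proof.* We have $e^{i\phi\cdot x}=\prod_j(\cos\phi_j+ix_j\sin\phi_j)$. The squared moduli of its Fourier coefficients of order at most $k$ thus sum to at most
$$e^k\prod_j\big(\cos^2\phi_j+e^{-1}\sin^2\phi_j\big)\le\exp\Big(k-0.6\sum_j\sin^2\phi_j\Big).$$
The claim follows by Cauchy–Schwarz. ∎

**Lemma 3.3.** *Let $h\in P_d$ be harmonic with $\|h\|=1$, let $|\theta|\le1$, and put $Z(\theta)=\prod_j\cos(\theta w_j)$. Then*
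$$\big|\mathbf E[h^2e^{i\theta\ell}]-Z(\theta)\big|\le Z(\theta)\big(e^{\theta^2W/10}-1\big).$$

*Proof.* Put $\tau_j=\tan(\theta w_j)$, so that $e^{i\theta\ell}=Z(\theta)\prod_j(1+i\tau_jx_j)$. The last product is a complex product density of total mass 1. Under it, $x_j-i\tau_j$ has mean $0$ and its square has mean $1+\tau_j^2$.

Define the multilinear polynomial $g(x)=h(x+i\tau)$. Then $h=\sum_S\hat g(S)\prod_{j\in S}(x_j-i\tau_j)$. When we square and integrate, the cross terms vanish, leaving
$$\mathbf E[h^2e^{i\theta\ell}]=Z(\theta)\sum_{|S|\le d}\hat g(S)^2\prod_{j\in S}(1+\tau_j^2). \tag{7}$$

Being harmonic, $h$ is unchanged by translations by complex multiples of $w$. Setting $\delta=\tau-\theta w$, we obtain
$$g(x)=h(x+i\delta)=\big(e^{i\partial_\delta}h\big)(x).$$
By (4), $\|\delta\|_2\le|\theta|^3\sqrt W$. Hence (5) gives
$$\|g-h\|\le e^{\alpha}-1,\qquad\text{where }\alpha=|\theta|^3\sqrt{dW}.$$
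Again by (4), each product in (7) lies in $[1,e^\beta]$, where $\beta=3d\theta^2$. The sum in (7) therefore differs from $\sum_S\hat h(S)^2=1$ by at most
$$(e^\beta-1)\|g\|^2+\|g-h\|\,\|g+h\|\le(e^\beta-1)e^{2\alpha}+(e^{2\alpha}-1)=e^{2\alpha+\beta}-1.$$
Finally, $d\le W/1000$ implies $2\alpha+\beta\le\theta^2W/10$. ∎

**Theorem 3.4 (Key property of weighted sums).** *For every $q\in P_{2d-1}$ and every harmonic $h\in P_d$,*
$$|\langle K,(\ell-t)q\rangle|\le2e^{-W/5}\|q\|,\qquad \langle K,h^2\rangle\ge\frac{\|h\|^2}{\sqrt W}.$$

*Proof.* The first inner product equals $2\,\mathbf E[q\sin(\ell-t)]$, whose absolute value is at most $2|\mathbf E[qe^{i\ell}]|$. By Lemma 3.2 and (4), this is at most $2e^{d-0.21W}\|q\|\le2e^{-W/5}\|q\|$.

For the second, assume $\|h\|=1$. By (4), $e^{-\theta^2W}\le Z(\theta)\le e^{-\theta^2W/2}$ for $|\theta|\le 1$. Lemma 3.3 and the inequality $\cos\theta t\ge1-\theta^2t^2/2$ give
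$$\langle K,h^2\rangle\ge\int_{-1}^1e^{-\theta^2W}d\theta-\frac{t^2}2\int_{\mathbb R}\theta^2e^{-\theta^2W/2}d\theta-\int_{\mathbb R}\big(e^{-0.4\theta^2W}-e^{-0.5\theta^2W}\big)d\theta.$$
Since $W\ge1000$ and $t^2\le W/4$, the right-hand side is at least
$$\frac1{\sqrt W}\Big(1.77-\frac{\sqrt{2\pi}}8-\sqrt{2.5\pi}+\sqrt{2\pi}\Big)>\frac1{\sqrt W}.\qquad∎$$

## 4. Making the Equation Exact by a Change of Density

Theorem 3.4 leaves an exponentially small correlation between $K$ and the multiples of $\ell-t$. This error cannot be ignored, because a refutation may use multipliers of any magnitude. We remove it by perturbing $K$. The perturbation is small provided that multiplication by $\ell-t$ is well conditioned, which we verify by the commutator argument behind Heisenberg's uncertainty principle.

**Lemma 4.1.** *If $q\in P_k$ and $4(k+1)\le W$, then $\|(\ell-t)q\|\ge\|q\|/2$.*

*Proof.* Let $q'=(\partial_w^*-\partial_w)q$. Then $\langle q,q'\rangle=0$, so (6) gives
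$$\langle(\ell-t)q,q'\rangle=\|\partial_w^*q\|^2-\|\partial_wq\|^2\ge(W-2k)\|q\|^2\ge\frac W2\|q\|^2.$$
By (5), $\|q'\|\le2\sqrt{(k+1)W}\,\|q\|\le W\|q\|$. Cauchy–Schwarz completes the proof. ∎

**Theorem 4.2.** *The equation $\ell=t$ has a pseudo-expectation of degree $2d$.*

*Proof.* Let $I=(\ell-t)P_{2d-1}$, and let $K_I$ be the orthogonal projection of $K$ onto $I$. Theorem 3.4 and Lemma 4.1 show that $|\langle K,f\rangle|\le4e^{-W/5}\|f\|$ for all $f\in I$. Hence $\|K_I\|\le4e^{-W/5}$.

The density $K'=K-K_I$ is exactly orthogonal to $I$. For a nonzero harmonic $h\in P_d$, Theorem 3.4 and (3) give
$$\langle K',h^2\rangle\ge\big(W^{-1/2}-4\cdot3^de^{-W/5}\big)\|h\|^2>0.$$
In particular, $\langle K',1\rangle>0$.

Now let $p\in P_d$ be arbitrary, and write $p=h+(\ell-t)q$ as in Lemma 3.1. Then $p^2-h^2=(\ell-t)q(p+h)\in I$, so $\langle K',p^2\rangle=\langle K',h^2\rangle\ge0$. The functional $\tilde{\mathbf E}[f]=\langle K',f\rangle/\langle K',1\rangle$ has all the required properties. ∎

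The same estimates yield a known fact about the middle layer of the cube (see [7]), which we need in the next section.

**Lemma 4.3.** *Let $M$ be even and $1\le k\le M/1000$. If $f\in P_k$ vanishes on $\{u\in\{-1,1\}^M:\sum u_j=0\}$, then $f\in(\sum u_j)P_{k-1}$.*

*Proof.* Take $w=(1,\dots,1)$ and $t=0$. By Lemma 3.1, it suffices to show that a harmonic $h\in P_k$ vanishing on this set is zero. Since $\ell$ takes even values,
$$0=\pi\,\mathbf E\big[h^2\mathbf 1_{\ell=0}\big]=\int_{-\pi/2}^{\pi/2}\mathbf E[h^2e^{i\theta\ell}]\,d\theta.$$
The range $|\theta|\le1$ contributes at least $\|h\|^2/\sqrt M$ by Theorem 3.4. The remaining range contributes at most $2\cdot3^ke^{-M/5}\|h\|^2$ in absolute value, by Lemma 3.2 and (3). Thus $h=0$. ∎

## 5. Reduction to a Problem over the Reals

By Theorem 4.2, a low-degree proof must treat a sum of many bits as though it could equal any small real number. We now show that this remains true when equations among such sums are expressed by a CNF formula.

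**Theorem 5.1 (Reduction to the reals).** *Let $g_1,\dots,g_r\in\mathbb Z[z_1,\dots,z_m]$ have degree at most 2, and let $d\ge1$ be an integer. Put $n=20000dr$. Let $x$ consist of $m$ blocks of $n$ variables, and let $z_a(x)$ be the sum of block $a$.*

*In time polynomial in $m,r,d$ and the sum of the absolute values of the coefficients, one can construct a 3-CNF formula $F$ on $L$ variables, including $x$, with the following properties.*

1. *Each $g_i(z(x))$ is a combination of the clauses of $F$ with multipliers of degree at most 1.*
2. *Suppose $z^*\in[-1,1]^m$ satisfies $|g_i(z^*)|\le\eta$ for all $i$. Then every refutation of $F$ of degree at most $d$ and norm $\nu$ obeys $\eta(1+\nu)\ge2^{-O(L^2)}$. In particular, no such refutation exists if $\eta=0$.*

*Proof.* **The formula.** Expand $2g_i(z(x))$ as a sum of an even number of terms of the form $\pm1$, $\pm x_j$, or $\pm x_jx_k$. Append $n$ pairs of terms $+1,-1$. This gives
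$$2g_i(z(x))=\sum_{\alpha=1}^{M_i}T_{i\alpha}(x),$$
where $M_i\ge2n$ is even and each $T_{i\alpha}$ takes values $\pm1$. The formula asserts that for each $i$, the positive terms can be perfectly matched to the negative ones.

We omit the index $i$. The new variables are signs $u_\alpha$, edge bits $e_{\alpha\beta}=e_{\beta\alpha}\in\{0,1\}$ (with $e_{\alpha\alpha}=0$), and bits $s_{\alpha\beta}\in\{0,1\}$. The constraints are:

- (a) $u_\alpha=T_\alpha(x)$;
- (b) $e_{\alpha\beta}(u_\alpha+u_\beta)=0$;
- (c) $s_{\alpha0}=0$, $s_{\alpha M_i}=1$, and $s_{\alpha\beta}=s_{\alpha,\beta-1}+e_{\alpha\beta}$ for $1\le\beta\le M_i$.

Each constraint involves at most three variables. We include one clause for each assignment that violates it.

The polynomial of each constraint is a linear combination of its clauses. By telescoping (c), so is $1-\sum_\beta e_{\alpha\beta}$. Property 1 now follows from
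$$\sum_\alpha T_\alpha=\sum_\alpha(T_\alpha-u_\alpha)+\sum_\alpha u_\alpha\Big(1-\sum_\beta e_{\alpha\beta}\Big)+\sum_{\alpha<\beta}e_{\alpha\beta}(u_\alpha+u_\beta).$$

For property 2, fix a refutation of degree at most $d$ and norm $\nu$.

**Averaging over matchings.** Let $\sigma_i=\sum_\alpha u_{i\alpha}$, and let $U$ be the set of all $u$ with $\sigma_1=\cdots=\sigma_r=0$. Fix any $x$ and any $u\in U$. Independently for each $i$, choose a uniformly random perfect matching between the positive and negative entries of $u_i$. Let $\pi$ be the union of these matchings, and set $e$ and $s$ accordingly. All clauses of types (b) and (c) are then satisfied.

Let $M=\max M_i$, and let $\mathcal R$ be the set of partial matchings with at most $d$ edges, each edge lying within one group $i$. A literal in $e$ or $s$ is determined by the partner of one vertex, so it is a sum of at most $M$ edge indicators. Every polynomial $p$ of the refutation therefore takes the form
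$$p=\sum_{\rho\in\mathcal R}c_\rho(x,u)\,\mathbf 1[\rho\subseteq\pi],\qquad \deg c_\rho\le d,\qquad \sum_\rho|c_\rho(x,u)|\le M^d|p|.$$

For $u\in U$, consider the positive semidefinite matrix
$$G(u)_{\rho\rho'}=\Pr[\rho\cup\rho'\subseteq\pi],\qquad\rho,\rho'\in\mathcal R,$$
and its positive semidefinite square root $N(u)$. The entries of both matrices lie in $[-1,1]$.

Permuting the indices within each group conjugates $G(u)$ by a permutation matrix. By uniqueness of the square root, it conjugates $N(u)$ in the same way. (This observation is standard in symmetry reduction [9].) If two points of $U$ agree on the vertices of $\rho\cup\rho'$, then some such permutation fixes those vertices and maps one point to the other. Hence $N(u)_{\rho\rho'}$ depends on at most $4d$ coordinates of $u$. It thus extends to a polynomial of degree at most $4d$ that is bounded by 1 on the whole cube.

For $u\in U$ we now have
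$$\mathbf E_\pi[p^2]=\sum_{\rho'}\Big(\sum_\rho N(u)_{\rho'\rho}\,c_\rho(x,u)\Big)^2,$$
a sum of squares of polynomials of degree at most $5d$. Similarly, $\mathbf E_\pi[p]=\sum_\rho G(u)_{\rho\varnothing}\,c_\rho(x,u)$ agrees on $U$ with a polynomial of degree at most $3d$.

Averaging the refutation over $\pi$ therefore produces a polynomial
$$R(x,u)=1+\sum_k\tilde p_k^{\,2}+\sum_{C\text{ of type (a)}}\tilde q_C\,C$$
that vanishes whenever $u\in U$. It satisfies
$$\deg\tilde p_k\le5d,\qquad\deg R\le10d,\qquad \|R\|\le1+|\mathcal R|M^{2d}\nu\le L^{O(d)}(1+\nu).$$

**Dividing by the equations.** Let $V_i$ be the space of polynomials in $u_i$ of degree at most $10d$. Let $V_i'$ be the orthogonal complement in $V_i$ of $\sigma_iP_{10d-1}$, and let $\Pi_i$ be the orthogonal projection onto $V_i'$, acting on the variables $u_i$ alone. Then
$$R=\Pi_r\cdots\Pi_1R+\sum_{i=1}^r(1-\Pi_i)\Pi_{i-1}\cdots\Pi_1R.$$
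The $i$th summand has the form $\sigma_iQ_i$, where $Q_i$ has degree at most $10d$ in $x$ and in each group $u_j$. Applying Lemma 4.1 coefficientwise gives $\|Q_i\|\le2\|R\|$.

It follows that the first term also vanishes for $u\in U$. By Lemma 4.3, restriction to $\{\sigma_i=0\}$ is injective on $V_i'$. Restriction to $U$ is therefore injective on $V_1'\otimes\cdots\otimes V_r'$, and the first term is zero. We conclude that $R=\sum_i\sigma_iQ_i$.

**Passing to the reals.** Substitute $u=T(x)$. The clauses of type (a) vanish, and we obtain
$$1+\sum_k\tilde p_k(x,T(x))^2=2\sum_ig_i(z(x))\,Q_i(x,T(x)). \tag{8}$$
The squared polynomials have degree at most $10d$, and each $Q_i(x,T(x))$ has degree at most $30dr$.

For each block $a$, Theorem 4.2 supplies a pseudo-expectation of degree $40dr$ for the equation $z_a(x)=z_a^*$. Let $\tilde{\mathbf E}$ be their tensor product. It is nonnegative on the squares in (8), because a tensor product of positive semidefinite forms is positive semidefinite.

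The difference $g_i(z)-g_i(z^*)$ is a combination of the $z_a-z_a^*$ with affine multipliers. Applying $\tilde{\mathbf E}$ to (8) thus yields
$$1\le2\eta\sum_i\big|\tilde{\mathbf E}[Q_i(x,T(x))]\big|.$$
Since $|\tilde{\mathbf E}[\chi_S]|\le1$, the $i$th term is at most $2^{L/2}\max|Q_i|\le2^L\|Q_i\|$. Together with the bound on $\|R\|$ and the inequalities $d,r\le L$, this proves property 2. ∎

## 6. Main Result and Consequences

The main result follows from Theorem 4.2 once the target has been centered.

*Proof of Theorem 1.* A refutation has degree at least 1, so we may assume that $\gamma^2n\ge1000$. Since $2\gamma nB\le A$, we can greedily choose a set $J$ whose total weight $A_J$ satisfies
$$2\gamma nB-B<A_J\le2\gamma nB.$$
The hypothesis on $b$ gives $0\le b-A_J/2\le A-A_J$. The variables outside $J$ can therefore be fixed so that their weighted sum is within $B/2$ of $b-A_J/2$.

For $j\in J$, substitute $y_j=(1+x_j)/2$ and put $w_j=a_j/B$. After scaling, the equation becomes $w\cdot x=t$ with $|t|\le1$. By Cauchy–Schwarz,
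$$W\ge\frac{(A_J/B)^2}{n}\ge\frac{(2\gamma n-1)^2}n\ge\gamma^2n.$$
Theorem 4.2 rules out a refutation of degree at most $2\lfloor\gamma^2n/1000\rfloor$, and this number is at least $\gamma^2n/1000$. A refutation of (2) would restrict to a refutation of $w\cdot x=t$ of no larger degree. ∎

### Random instances

**Theorem 6.1.** *Let $B\ge1$ be any integer, and choose $a_1,\dots,a_n$ independently and uniformly from $\{1,\dots,B\}$. With probability at least $1-e^{-n/18}$, the following holds. For every $b\in[A/4,3A/4]$ and every assignment to at most $n/24$ variables, any refutation of the restricted equation (2) has degree $\Omega(n)$ and size $2^{\Omega(n)}$.*

*Proof.* By Hoeffding's inequality, $A\ge nB/3$ with the stated probability. The target is then at least $nB/12$ from both ends of its range, and at least $nB/24$ from them after the restriction. Replace the weights of the fixed variables by zero, and apply Theorem 1 with $\gamma=1/24$. The size bound follows from Theorem 2.1. ∎

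For $B\ge2^n$, almost all integer targets in this range are unattainable, yet none can be refuted in low degree. For a planted target, a low-degree proof cannot rule out any guess for $n/24$ of the variables.

**Remark 6.2.** The same conclusion holds for number partitioning with independent standard Gaussian weights. Fix the variables with $|w_j|>1$, choosing signs greedily so that their signed sum is at most $\max_j|w_j|$ in absolute value. With high probability, this is $O(\sqrt{\log n})$ and the remaining weights have $W=\Omega(n)$. Theorem 4.2 then gives a pseudo-expectation of degree $\Omega(n)$ for $w\cdot x=0$.

### Bit complexity

*Proof of Theorem 2(1).* Apply Theorem 5.1, with $d=m$, to the system
$$2z_1-1=0,\qquad z_a^2-z_{a+1}=0\quad(1\le a<m),\qquad z_m=0.$$
The resulting formula $F$ has $m^{O(1)}$ variables.

Put $c_a=2^{-2^{a-1}}$ and $\epsilon_a=z_a-c_a$. Modulo linear combinations of the equations,
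$$\epsilon_1\equiv0,\qquad\epsilon_{a+1}\equiv2c_a\epsilon_a+\epsilon_a^2,\qquad\epsilon_m\equiv-c_m.$$
Thus $-c_m$ is congruent to a positive combination of the $\epsilon_a^2$. By property 1, $F$ has a refutation of degree 4.

On the other hand, the point $z^*=c$ satisfies every equation to within $\eta=c_m$. By property 2, every refutation of $F$ of degree at most $m$ has norm $2^{\Omega(2^m)}$.

We exclude refutations of higher degree by the standard substitution argument [3]. Obtain $F^\oplus$ by replacing each variable of $F$ with the parity of two new variables. Each clause of $F$ is replaced by the clauses that exclude its falsifying assignments. Then $F^\oplus$ is a 6-CNF formula with a refutation of degree 8.

Consider any refutation of $F^\oplus$ of size less than $(4/3)^{m/3}$. In each pair of variables, choose one at random and give it a random value. A monomial that meets at least $m/3$ pairs survives with probability at most $(3/4)^{m/3}$. Some restriction therefore eliminates all such monomials. For large $m$, what remains is, up to renaming literals, a refutation of $F$ of degree at most $m$ and no larger norm.

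Every refutation of $F^\oplus$ thus has size $2^{\Omega(m)}$ or norm $2^{\Omega(2^m)}$. In either case its bit size is $2^{\Omega(m)}$. ∎

### Deciding refutability

*Proof of Theorem 2(2).* After subtracting 1 from the output of the program, it suffices to decide whether the output is nonnegative. Represent the value of each gate as $\alpha/\beta$, with $|\alpha|\le1$ and $0<\beta\le1$, as follows:

- at the input, $\alpha=\beta=1$;
- at a product gate, $\alpha=\alpha'\alpha''$ and $\beta=\beta'\beta''$;
- at a sum or difference gate, $2\alpha=\alpha'\beta''\pm\alpha''\beta'$ and $2\beta=\beta'\beta''$.

Add a new variable $\xi$ and the equation $\xi^2=\alpha_{\rm out}$. Apply Theorem 5.1 to this system with $d=6$. If the output is nonnegative, the system has an exact solution with all coordinates in $[-1,1]$, so $F$ has no refutation of degree at most 6.

Suppose now that the output is negative. We follow Berkholz's simulation of polynomial calculus [4], regarding each variable of the system as the sum of its block. Write $f\preceq g$ if, on the cube, $g-f$ is a sum of squares of quadratics plus multiples of the equations by quadratics. For each gate variable $z$, let $c$ be its true value and $\epsilon=z-c$. We claim that $\epsilon^2\preceq0$.

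The claim is clear at the input. For the inductive step, use $z'z''-c'c''=z''\epsilon'+c'\epsilon''$. Modulo the defining equation of $z$, the error $\epsilon$ is then a linear combination of at most four terms, each of the form $z''\epsilon'$ or $\epsilon''$. Moreover,
$$n^2-(z'')^2=\sum_{j<k}(x_j-x_k)^2,$$
where the sum ranges over the block of $z''$. This identity and Cauchy–Schwarz bound $\epsilon^2$, in the order $\preceq$, by a nonnegative combination of earlier squared errors. The claim follows.

At the output, the true value $c$ of $\alpha_{\rm out}$ is negative, and
$$c^2\preceq(\xi^2+|c|)^2\preceq\epsilon^2\preceq0.$$
Dividing by $c^2$ gives a refutation of the system. By property 1, it yields a refutation of $F$ of degree at most 6. ∎
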